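\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\def\mc{\mathcal}
\def\mf{\mathfrak}
\def\C{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\g{\mathfrak{g}}
\def\tg{\widetilde{\mathfrak{g}}}
\def\one{\mathbf{1}}
\def\bd{\mathbf{d}}
\def\dif{\partial}
\def\bi{{\bar\imath}}
\def\HH{\mathrm{HH}}
\def\HY{\mathrm{HY}}
\def\rHHH{\overline{\mathrm{HHH}}}
\def\St{\mathrm{St}}
\def\sHom{\mathcal{H}om}
\def\sEnd{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\title{On Hamiltonian symmetries of HOMFLYPT homology}
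\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Lie algebra of polynomial Hamiltonian vector fields on the plane acts on the $y$-ified HOMFLYPT homology of every link, extending the action of the tautological classes. This was conjectured by Gorsky and Mellit, who established it for $(n,n+1)$ torus knots.

The action extends to a Lie superalgebra containing Rasmussen's differentials $d_N$. In particular, these differentials and their mirror images all anticommute.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}
\subsection{Background}
The triply graded homology of Khovanov and Rozansky \cite{KR} can be computed from the Hochschild cohomology of the Rouquier complex of a braid \cite{Kh}. Much of what is known about its structure comes from operators acting on it. Dunfield, Gukov and Rasmussen \cite{DGR} predicted a symmetry of the reduced theory, together with anticommuting differentials $d_N$ and $d_{-N}$ exchanged by that symmetry. Rasmussen \cite{Ra} constructed $d_N$ as the first differential of a spectral sequence converging to $\mf{sl}_N$ homology. Khovanov and Rozansky \cite{KRWitt} lifted the vector fields $x^{m+1}\dif_x$ to homology. Qi and Sussan \cite{QS} used the field $x^2\dif_x$ in characteristic $p$ to categorify the Jones polynomial at a root of unity.

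The $y$-ified homology $\HY(L)$ of Gorsky and Hogancamp \cite{GH} has two variables $x_c,y_c$ for each component of a link $L$, so the line is replaced by a plane. Gorsky, Hogancamp and Mellit \cite{GHM} constructed commuting operators $F_1,F_2,\dots$ on $\HY(L)$, called tautological classes. They proved a hard Lefschetz theorem for $F_2$, which gives an action of $\mf{sl}_2$ and the predicted symmetry. We call the conjugate of an operator by the Weyl element of $SL_2$ its \emph{mirror}. Chandler and Gorsky \cite{CG} studied the $\mf{sl}_2$-modules generated by the $d_N$, and deduced that $d_1$ anticommutes with its mirror.

On the variables $x_c,y_c$, the class $F_k$ acts as the Hamiltonian vector field of $x^k$. Polynomial Hamiltonian vector fields form the Lie algebra
\[
\mc H_2=\C[x,y]/\C,\qquad \{f,g\}=f_xg_y-f_yg_x,
\]
which is also central to the proof of the $P=W$ conjecture in \cite{HMMS}. Gorsky and Mellit conjectured that, for every link, the $F_k$ and their mirrors extend to an action of $\mc H_2$ on $\HY(L)$. For a knot, they conjectured that the subalgebra $\mc H_2^{\ge2}$ spanned by monomials of degree at least two acts on the reduced homology $\rHHH(L)$ \cite[Conjecture 1.6]{GM}. They obtained this action for $(n,n+1)$ torus knots by identifying the homology with a space of diagonal coinvariants.

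The difficulty for a general link is that the lowering operator of $\mf{sl}_2$ is known only on homology. Representation theory dictates which operator $D_f$ must correspond to a polynomial $f$. It does not give relations such as $[D_{x^3},D_{y^3}]=3[D_{x^2y},D_{xy^2}]$.

\subsection{Methodology}
We prove the conjecture in a stronger form, which includes the differentials. Coefficients are in $\C$ throughout.

\begin{thm*}
Let $L$ be the closure of a braid. There are operators $D_f$ and $\iota_f$ on $\HY(L)$, linear in $f\in\C[x,y]$, with $D_1=0$, $D_{x^k}=F_k$ and $\iota_{x^N}=d_N$, such that
\[
[D_f,D_g]=D_{\{f,g\}},\qquad [D_f,\iota_g]=\iota_{\{f,g\}},\qquad \iota_f\iota_g+\iota_g\iota_f=0,
\]
and $[D_f,g(x_c,y_c)]=\{f,g\}(x_c,y_c)$. The mirrors of $F_k$ and $d_N$ are $\pm D_{y^k}$ and $\pm\iota_{y^N}$. The $\mc H_2$-module $\HY(L)$ is a link invariant. If $L$ is a knot, then $\mc H_2^{\ge 2}$ and the $\iota_g$ act on $\rHHH(L)$.
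\end{thm*}

Our construction resembles the mechanism of \cite{KRWitt,QS}. There a vector field is lifted to the Rouquier complex, and the lift can be twisted by a polynomial. In \cite{QS} the field then acts on Hochschild homology in two compatible ways, by Lie derivative and by contraction. Our $D_f$ and $\iota_g$ are a Lie derivative and a contraction as well. A Hamiltonian of degree at least two in $y$ does not give a derivation of Soergel bimodules, so our construction differs in two respects.

First, we replace the variables $x,y$ by matrices $X,Y$. The Rouquier complex becomes a matrix factorization, of the kind introduced by Oblomkov and Rozansky \cite{OR1}. Second, we replace vector fields by cohomology classes of polyvector fields. We show that such a class lifts to the Rouquier complex, again up to a polynomial twist.

A noncommutative polynomial $f$ gives such a class $\Phi_f$, because the function $\sum_i f(x_i,y_i)-\tr f(X,Y)$ is exact for two different reasons. The main points are that $\Phi_f$ depends only on the image of $f$ in $\C[x,y]$, and that $F_k$ takes $\Phi_f$ to $\Phi_{\{x^k,f\}}$. The $\mf{sl}_2$-action then gives all the relations up to twists, and a determinant argument removes the twists.

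Several ingredients come from earlier work. Traces of noncommutative polynomials were used as Hamiltonians by Kontsevich \cite{Ko}. The definition of $\Phi_f$ is suggested by the treatment of Lagrangian intersections in Rozansky--Witten theory \cite{KRS}. Formula \eqref{eq-gen} is a twisted Hochschild--Kostant--Rosenberg map, written with Quillen's superconnections \cite{Qu}. The results of Section \ref{sec-St} are versions of theorems of Oblomkov and Rozansky \cite{OR2}; see also \cite{Be,Do}. We prove them in the form that we need.

\subsection{Outline}
Section \ref{sec-poly} constructs operators on morphisms of matrix factorizations from polyvector fields. Section \ref{sec-taut} reviews $y$-ified homology and the tautological classes.

In Section \ref{sec-St} we express Soergel bimodules and their Hochschild cohomology through the Steinberg variety. Section \ref{sec-model} gives the resulting model of $\HY(L)$ and constructs the classes $\Phi_f$.

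The theorem is proved in Section \ref{sec-main}. Section \ref{sec-ex} describes the action for unlinks and two-strand torus links.

\section{Operators from polyvector fields}\label{sec-poly}
In this section we develop the lifting procedure for an arbitrary potential.

\subsection{Conventions}
Put $V=\C^n$, $G=GL(V)$ and $\g=\mf{gl}(V)$. Let $\mathsf B\subset G$ be the lower triangular subgroup, with Lie algebra $\mf b$ and nilradical $\mf n$. All objects have an internal and a homological degree. The letters $q$ and $t$ denote the bidegrees $(2,0)$ and $(-2,2)$, and also the corresponding shifts. Differentials have bidegree $(0,1)$. Signs are governed by the homological degree, and brackets are supercommutators.

Our varieties are quasi-projective and carry an action of $G\times(\C^*)^2$. The torus records the bidegree, and functions have even homological degree. A complex of sheaves means an equivariant quasi-coherent sheaf with an $\mc O$-linear differential. Its hypercohomology $\bH$ is computed by the \v Cech complex of a finite torus-stable affine cover. It is a rational $G$-module, and we write $\bH_G$ for its invariants.

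The cover need not be $G$-stable, but $\g$ acts on the \v Cech complex. Localizing at the augmentation ideal of the centre of $U(\g)$ gives a complex $\check C_G$ with cohomology $\bH_G$. Every $G$-invariant differential operator acts on $\check C_G$.

\begin{lem}\label{lem-weights}
Let $E$ be a complex of rational $\mathsf B$-modules whose weights are sums of weights of $\mf n^*$. Then $\bH_G(G/\mathsf B,E)$ is the cohomology of the zero weight space $E_0$.
\end{lem}
\begin{proof}
It is computed by the Chevalley--Eilenberg complex $(\Lambda\mf n^*\otimes E)_0=E_0$.
\end{proof}

\subsection{A homotopy formula}
Let $C$ be a smooth variety and $W$ a $G$-invariant function of degree $qt$. Let $M_1,M_2$ be matrix factorizations of $W$, that is, equivariant vector bundles with operators $\bd$ of bidegree $(0,1)$ such that $\bd^2=W$. The sheaves
\[
\mc H=\sHom(M_1,M_2),\qquad \mc K=\sEnd(M_1)\oplus\sEnd(M_2)
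\]
are complexes under $\delta=[\bd,-]$. Let $\mc P$ be the exterior algebra on the tangent sheaf $\mc T_C$, with the Koszul differential $d\zeta=\zeta(W)$.

Let $\mf k$ be the even part of $\mc K$. Let $\mf a$ be the sheaf of pairs of even first-order differential operators on $M_1$ and $M_2$ whose symbols are one and the same vector field. There is an exact sequence $0\to\mf k\to\mf a\to\mc T_C\to0$. Put
\[
\widetilde{\mc P}=\mathrm{Sym}\,\mf k\otimes\Lambda\mf a,\qquad d\phi=\underline\phi,\qquad d\underline\alpha=[\alpha,W]\qquad(\phi\in\mf k,\ \alpha\in\mf a),
\]
where underlined elements are generators of $\Lambda\mf a$. Locally, $\widetilde{\mc P}$ is the tensor product of $\mc P$ with a polynomial de Rham complex. Hence the projection $\widetilde{\mc P}\to\mc P$ is a quasi-isomorphism.

We define an even map $\gamma:\widetilde{\mc P}\to\mc K$ and an odd map $b:\widetilde{\mc P}\to\sEnd_\C(\mc H)$ by generating functions. Let $\phi$ be a combination of sections of $\mf k$ with even nilpotent parameters as coefficients. Let $\alpha$ be a combination of sections of $\mf a$ with odd parameters as coefficients. For $\omega=\exp(\phi+\underline\alpha)$ and $\lambda=[\alpha,\bd]-\phi$, set
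\begin{equation}\label{eq-gen}
\gamma(\omega)=e^\lambda,\qquad b(\omega)m=\int_0^1e^{s\lambda}[\alpha,m]e^{(1-s)\lambda}\,ds\qquad(m\in\mc H).
\end{equation}
The commutators here are $\mc O$-linear operators, and they depend $\mc O$-linearly on $\alpha$. Comparing coefficients of the parameters therefore defines $\mc O$-linear maps $\gamma$ and $b$.

\begin{lem}\label{lem-homotopy}
For every $\omega\in\widetilde{\mc P}$ we have $\gamma(d\omega)=\delta\gamma(\omega)$ and $[\delta,b(\omega)]+b(d\omega)=[\gamma(\omega),-]$.
\end{lem}
\begin{proof}
It is enough to take $\omega=\exp(\phi+\underline\alpha)$. Let $\epsilon$ be a further odd parameter and let $\sigma=1+\epsilon\delta$. This is conjugation by $1+\epsilon\bd$, so it is multiplicative. We have
\[
\omega+\epsilon\,d\omega=e^{-\epsilon[\alpha,W]}\exp(\phi+\underline{\alpha+\epsilon\phi}),\qquad \delta\lambda=-[\alpha,W]-\delta\phi .
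\]
Since $[\epsilon\phi,\bd]=-\epsilon\,\delta\phi$, replacing $\omega$ by $\omega+\epsilon\,d\omega$ in \eqref{eq-gen} replaces $\lambda$ by $\sigma\lambda$ and $\alpha$ by $\alpha+\epsilon\phi$. This proves the first identity. Also $\sigma\alpha=\alpha+\epsilon\phi+\epsilon\lambda$, so
\[
\sigma\bigl(b(\omega)m\bigr)-b(\omega+\epsilon\,d\omega)(\sigma m)=\epsilon\int_0^1e^{s\lambda}[\lambda,m]e^{(1-s)\lambda}ds=\epsilon[e^\lambda,m].
\]
The coefficient of $\epsilon$ is the second identity.
\end{proof}

\subsection{Lifting up to a twist}
Fix an invariant open set $U\subset C\times V$, and pull $\mc H$ back to it.

\begin{lem}\label{lem-jacobian}
If $\zeta$ is a global vector field on $C$, then $\zeta(W)$ acts by zero on $\bH(U,\mc H)$. The cohomology sheaves of $\mc H$ are supported on the critical locus of $W$.
\end{lem}
\begin{proof}
The class of $\zeta(W)$ vanishes in $\bH(C,\mc P)=\bH(C,\widetilde{\mc P})$. So does its image $\zeta(W)\cdot\mathrm{Id}\in\bH(C,\mc K)$ under $\gamma$. The same argument on affine open sets gives the second claim.
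\end{proof}

\begin{prop}\label{prop-lift}
Suppose that $\bH_G(C,\mc K)$ is even. Then every odd class $\omega\in\bH_G(C,\mc P)$ determines an operator $\mathsf D(\omega)$ on $\bH_G(U,\mc H\otimes\Lambda V^*)$, well defined modulo the operators $[e,-]$ with $e\in\bH_G(C,\mc K)$. The map $\mathsf D$ is linear, of bidegree $(0,-1)$.

Let $\nabla$ be a $G$-invariant global section of $\mf a$ commuting with $\bd$, whose symbol $\zeta$ satisfies $\zeta(W)=0$. Write $\nabla$ also for the induced operator on $\mc H$, and $L_\zeta$ for the Lie derivative on $\mc P$. Then, up to the same ambiguity,
\[
\mathsf D(\zeta)=\nabla,\qquad[\nabla,\mathsf D(\omega)]=\mathsf D(L_\zeta\omega).
\]
\end{prop}
\begin{proof}
Let $\mc L$ be the complex of pairs $(e,\omega)\in\mc K\oplus\widetilde{\mc P}[1]$, with differential $(e,\omega)\mapsto(\delta e-\gamma(\omega),-d\omega)$. By Lemma \ref{lem-homotopy}, the rule
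\[
(e,\omega)\cdot m=[e,m]-b(\omega)m
\]
is an equivariant chain map $\mc L\otimes_\C\mc H\to\mc H$. It extends linearly over the functions on $V$ and over $\Lambda V^*$. Thus $\bH_G(C,\mc L)$ acts on $\bH_G(U,\mc H\otimes\Lambda V^*)$ by cup product. By the long exact sequence, an odd class $\omega$ lifts to $\bH_G(C,\mc L)$, uniquely up to $\bH_G(C,\mc K)$. We let $\mathsf D(\omega)$ be the action of a lift.

The cocycle $(0,\underline\nabla)$ lifts $\zeta$. Because $b$ is odd, \eqref{eq-gen} gives $b(\underline\nabla)=-[\nabla,-]$, and so $\mathsf D(\zeta)=\nabla$. Finally, $[\nabla,-]$ acts on $\mc K$, $\mf a$, $\widetilde{\mc P}$ and $\mc H$. Since it kills $\bd$ and $W$, it commutes with the differentials and satisfies the Leibniz rule for \eqref{eq-gen}. It induces $L_\zeta$ on $\mc P$. It therefore takes a lift of $\omega$ to a lift of $L_\zeta\omega$, which proves the last formula.
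\end{proof}

\section{Rouquier complexes and tautological classes}\label{sec-taut}
\subsection{The $y$-ified theory}
Let $R=\C[x_1,\dots,x_n]$ with $\deg x_i=q$, and let $S\subset R$ be the ring of symmetric polynomials. For a simple reflection $s$, put $B_s=R\otimes_{R^s}R$. Tensor products of the $B_s$ are the Bott--Samelson bimodules. We write $x_i'$ for the right action of $x_i$, and $h_k$ for the complete symmetric polynomials.

The Hochschild cohomology $\HH(B)$ is the cohomology of $B\otimes\Lambda(\theta_1,\dots,\theta_n)$ under $\sum(x_i-x_i')\theta_i$. Each $\theta_i$ has bidegree zero and Hochschild degree one. We record Hochschild degree by the variable $a$. For $N\ge0$ and any $R\otimes_SR$-module $B$, the operator
\[
d_N=\frac1{N+1}\sum_ih_N(x_i,x_i')\frac{\dif}{\dif\theta_i}
\]
acts on $\HH(B)$, naturally in $B$. This is Rasmussen's differential; see \cite{Ra} and \cite[Section 3]{BGHW}.

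Fix a braid $\beta$ with permutation $w$ and closure $L$, and write $\bi=w^{-1}(i)$. The Rouquier complex $T_\beta$ is an invertible bounded complex of Bott--Samelson bimodules. By \cite{GHM}, it carries supercommuting bimodule endomorphisms $\xi_i$ and $u_k$, of homological degrees $-1$ and $-2$, with
\begin{equation}\label{eq-GHM}
d\xi_i=x_i-x'_\bi,\qquad du_k=\sum_ih_{k-1}(x_i,x'_\bi)\xi_i.
\end{equation}
Adjoin variables $y_1,\dots,y_n$ of degree $t$. On $T_\beta[y]$, the following two operators commute:
\begin{equation}\label{eq-yify}
\bd=d+\sum_iy_i\xi_i,\qquad F_k=u_k+\sum_ih_{k-1}(x_i,x'_\bi)\frac{\dif}{\dif y_i}.
\end{equation}

Choose a base index $c$ in each cycle of $w$, and let $\xi_{[c]}$ be the sum of the $\xi_i$ over that cycle. Then $\HY(L)$ is the cohomology of $\HH(T_\beta)[y_c]$ under $d+\sum_cy_c\xi_{[c]}$. It is a finitely generated module over $R_L=\C[x_c,y_c]$, where $c$ runs over the base indices. The tautological class is
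\begin{equation}\label{eq-closed}
F_k=u_k+\omega_k+\sum_ckx_c^{k-1}\frac{\dif}{\dif y_c}.
\end{equation}
Here $\omega_k\in R[\xi]$ is quadratic in the $\xi_i$, and is chosen so that $d(u_k+\omega_k)=\sum_ckx_c^{k-1}\xi_{[c]}$ holds formally when $x'=x$. The degree of $F_k$ is $q^{k-1}t^{-1}$.

\begin{thm}[\cite{GH,GHM}]\label{thm-GHM}
After an overall grading shift, the following hold.
\begin{enumerate}
\item[(i)] The graded $R_L$-module $\HY(L)$, with the operators $F_k$, is a link invariant. One has $[F_k,F_l]=0$, $[F_k,x_c]=0$ and $[F_k,y_c]=kx_c^{k-1}$.
\item[(ii)] There is an action of $\mf{sl}_2$ on $\HY(L)$ by homogeneous operators, with raising operator $\frac12F_2$ and weight $\deg_q-\deg_t$.
\item[(iii)] For a knot, $\HY(L)=\rHHH(L)\otimes\C[x,y]\otimes\Lambda(\theta)$. For a link, $\HY(L)$ and the tensor product of the homologies of the components become isomorphic after inverting the differences of the $y_c$. In particular, $\HY(L)$ has positive rank over $R_L$.
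\end{enumerate}
\end{thm}

\subsection{Closing a braid by a Koszul complex}
We need to write $\HY(L)$ as a space of morphisms. Let $K$ be the exterior algebra over $R$ on generators $e_1,\dots,e_n$ of homological degree $-1$, modulo their sums over the cycles of $w$. Put $de_i=x_i-x_\bi$. This is a Koszul resolution of $\C[x_c]$. Hence there are elements $u_k^K\in K$ with $du_k^K=\sum h_{k-1}(x_i,x_\bi)e_i$. Multiplication by $e_i$ and $u_k^K$ satisfies \eqref{eq-GHM} with $x'=x$, so \eqref{eq-yify} defines $\bd$ and $F_k$ on $K[y]$.

\begin{lem}\label{lem-closure}
The cohomology of $\Hom_R(K,\HH(T_\beta))[y]$ under $[\bd,-]$ is $\HY(L)$, and $[F_k,-]$ induces the tautological class.
\end{lem}
\begin{proof}
For a non-base index $j$ in the cycle of $c$, put $z_j=y_j-y_c$. Then $\sum y_ie_i=\sum z_je_j$, so $p(f)=f(1)|_{z=0}$ is a chain map to $\HH(T_\beta)[y_c]$. Precomposition with $\sum z_je_j$ is the Koszul differential of the regular sequence $(z_j)$, and it lowers the degree in $\Lambda(e)^*$. No other component of the differential lowers this degree. By the perturbation lemma, $p$ is a quasi-isomorphism.

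The term $u_k$ cancels in $p\circ[F_k,-]-F_k\circ p$. This difference is therefore a sum of operators
\[
f\mapsto A\cdot(\dif_y^\mu f)(\kappa)|_{z=0},\qquad A\in R[\xi,y_c],\quad\kappa\in K.
\]
Formal expressions of this type make up the free supercommutative $K$-algebra on $\xi_i$, $\dif_{y_i}$ and $y_c$. Its differential is given by $d\xi_i=de_i$ and $d\dif_{y_i}=\pm(\xi_i-e_i)$. Its cohomology is thus $R_L$, which lies in non-negative homological degrees. By \eqref{eq-GHM} and the choice of $\omega_k$, our difference is a cocycle of degree $-2$ in this complex. So it is a coboundary.
\end{proof}

\section{Soergel bimodules and the Steinberg variety}\label{sec-St}
In this section all $y_i$ are zero. We realize the functor $\HH$ as the hypercohomology of a sheaf of morphisms between factorizations.

\subsection{Bott--Samelson sheaves}
Let $\tg=G\times_{\mathsf B}\mf b$ be the variety of matrices $X$ with an invariant flag. The diagonal entries are functions $x_i$ on $\tg$. We use primes for the second factor of $\tg\times\tg$. The Steinberg variety $\St\subset\tg\times\tg$ is the complete intersection $X=X'$. Its components $Z_v$ are indexed by permutations. Put $\mc Z_v=\mc O_{Z_v}$.

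The bounded derived category of graded $G$-equivariant coherent sheaves on $\St$ is monoidal under convolution $*$, with unit $\one=\mc Z_1$. We write $\Ext$ for its morphisms of all bidegrees. We use the following result of Bezrukavnikov and Riche \cite[Sections 1, 2, 4 and 5]{BR}:
\begin{equation}\label{eq-BR}
\mc Z_s\text{ is invertible},\qquad\mc Z_v*\mc Z_s\cong\mc Z_{vs}\quad\text{if }\ell(vs)>\ell(v).
\end{equation}

For a set $I$ of simple reflections, let $\pi_I:\tg\to\tg_I=G\times_{P_I}\mf p_I$ forget the corresponding steps of the flag. Both varieties have $G$-invariant volume forms, of degrees $q^{\dim\mf b}$ and $q^{\dim\mf p_I}$. Thus $\pi_s^!=q^{-1}\pi_s^*$. Let $\mc B_s$ be the structure sheaf of $\tg\times_{\tg_s}\tg$. Convolution with $\mc B_s$ is $\pi_s^*\pi_{s*}$, so it is self-adjoint up to the shift $q$.

The variety $\tg\times_{\tg_s}\tg$ is $Z_1\cup Z_s$. For $s=s_i$, its component $Z_s$ is cut out by $x_i-x'_{i+1}$, and is a blow-up of $\tg$ along a smooth centre. Hence
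\begin{equation}\label{eq-rank1}
0\to q\one\to\mc B_s\to\mc Z_s\to0,\qquad\mc Z_s*\mc B_s\cong\mc B_s.
\end{equation}
By \eqref{eq-BR} and \eqref{eq-rank1}, any convolution of the $\mc B_s$ is an iterated extension of shifted sheaves $\mc Z_v$. We call it a \emph{Bott--Samelson sheaf}.

The open subset of $\St\times V$ where the vector is cyclic for $X$ is a $G$-torsor over $\mathrm{Spec}(R\otimes_SR)$. Descent gives an exact monoidal functor $\varkappa$ from sheaves to bimodules, with $\varkappa(\mc B_s)=B_s$. It is faithful on Bott--Samelson sheaves, because $X$ is regular at the generic point of each $Z_v$.

\subsection{Factorizations and stable triples}
\begin{lem}\label{lem-resolve}
On a smooth variety, let $\mc A$ be an equivariant sheaf of dg algebras in non-positive degrees, whose terms are vector bundles. Every bounded coherent dg $\mc A$-module has a resolution by a bounded dg $\mc A$-module whose terms are vector bundles.
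\end{lem}
\begin{proof}
Take a bounded-above resolution built from modules $\mc A\otimes E$, with $E$ an equivariant vector bundle. Its canonical truncation $\tau_{\ge-r}$ is a quotient $\mc A$-module. By smoothness, the lowest term of the truncation is locally free for large $r$.
\end{proof}

Let $C_0=\tg\times\tg\times\g$, where the last coordinate $Y$ has degree $t$. Put $W_0=-\tr Y(X-X')$. Let $\eta$ be a matrix of odd variables with $d\eta=X-X'$. A dg module $\mc F$ over $\mc O_{\tg\times\tg}[\eta]$ gives a factorization $\mc F[Y]$ of $W_0$, with $\bd=d-\tr(Y\eta)$. Complexes of sheaves on $\St$ are such modules, with $\eta=0$. For two of them put
\[
\mc E(\mc F,\mc G)=\sHom(P[Y],\mc G[Y]),
\]
where $P\to\mc F$ is a resolution as in Lemma \ref{lem-resolve}. Resolving $\mc G$ too gives a quasi-isomorphic complex, as one sees by filtering by the degree in $Y$. By \cite{Is,Hi},
\begin{equation}\label{eq-Isik}
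\bH_G(C_0,\mc E(\mc F,\mc G))=\Ext(\mc F,\mc G).
\end{equation}

A triple $(X,Y,v)$ is \emph{stable} if $v\in V$ generates $V$ under $X$ and $Y$. Let $U_0\subset C_0\times V$ be the stable locus, and set
\[
\Psi(\mc G)=\bH_G\bigl(U_0,\mc E(\one,\mc G)\otimes\Lambda V^*\bigr).
\]
Here $v$ has bidegree zero, and the variable $a$ records the exterior degree. The next lemma is familiar from flag Hilbert schemes \cite{GNR}.

\begin{lem}\label{lem-tower}
The stable locus of $\mf b\times\mf b\times V$ is a $\mathsf B$-torsor over an iterated projective bundle $\mc M_n$ over the space $\C^{2n}$ of diagonal entries.
\end{lem}
\begin{proof}
Let $\mc V_{k-1}$ be the tautological bundle of rank $k-1$ on $\mc M_{k-1}$. The off-diagonal parts of the $k$th rows of $X$ and $Y$, with the coordinate $v_k$, form a vector in $\mc V_{k-1}^*\oplus\mc V_{k-1}^*\oplus\mc O$. The unipotent part of the $k$th row of $\mathsf B$ translates this vector by the image of
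\begin{equation}\label{eq-gauge}
\mc V_{k-1}^*\to\mc V_{k-1}^*\oplus\mc V_{k-1}^*\oplus\mc O,\qquad u\mapsto\bigl(u(X-x_k),\,u(Y-Y_{kk}),\,uv\bigr).
\end{equation}
This map is fibrewise injective by stability. The enlarged triple is unstable exactly when $v$ lies in an invariant hyperplane mapping onto $\mc V_{k-1}$, that is, when the vector lies in the image of \eqref{eq-gauge}. So $\mc M_k$ is the bundle of lines in the cokernel of \eqref{eq-gauge} over $\mc M_{k-1}\times\C^2$. The kernel of $\mc V_k\to\mc V_{k-1}$ is $\mc O(1)$.
\end{proof}

\begin{lem}\label{lem-trace}
The $R$-module $\Psi(\mc G)$ is finitely generated, and $\Psi(\mc B_s*\mc G)\cong\Psi(\mc G*\mc B_s)$ as graded $S$-modules.
\end{lem}
\begin{proof}
The cohomology sheaves of $\mc E(\one,\mc G)$ are coherent. By Lemma \ref{lem-jacobian}, they are supported on the part of the critical locus lying over the diagonal of $\tg\times\tg$. There, in a basis adapted to the flag,
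\begin{equation}\label{eq-support}
X\in\mf b,\qquad Y\in\mf n,\qquad[X,Y]=0.
\end{equation}
Finite generation follows from Lemma \ref{lem-tower}.

The adjunctions $\pi_s^*\dashv\pi_{s*}\dashv\pi_s^!$ hold for factorizations \cite{BFK,EP}. They restrict to $U_0$, since stability does not involve the flags. Applying them in the first or the second factor identifies each of the two modules with $q\,\bH_G(U_0,\mc E(\mc B_s,\mc G)\otimes\Lambda V^*)$.
\end{proof}

\subsection{Products of distinct generators}
Let $\mc B_I$ be a convolution of the $\mc B_s$ with $s\in I$, each taken once, in any order.

\begin{prop}\label{prop-distinct}
We have $\Ext(\one,\mc B_I)\cong q^{|I|}R$ as a graded $S$-module. The module $\Psi(\mc B_I)$ lies in homological degree zero and is free over $S$, with Hilbert series
\begin{equation}\label{eq-series}
(1+a)^{n-|I|}(q+a)^{|I|}/(1-q)^n.
\end{equation}
\end{prop}
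\begin{proof}
Split $I=I_0\sqcup I_1$ according to the parity of the index. By rotating the word and commuting distant letters, we may assume that $\mc B_I=\mc B_{I_0}*\mc B_{I_1}=\pi^*\pi_*\one$, where $\pi=\pi_{I_0}\times\pi_{I_1}$. Since $I_0$ and $I_1$ are disjoint, $\pi$ embeds the diagonal $\tg$ in $\tg_{I_0}\times\tg_{I_1}$. Let $\mc N$ be its normal bundle, and let $P$ resolve $\mc O_{\tg}$ over $\mc O[\eta]$. By adjunction, we may replace $\mc E(\one,\mc B_I)$ by $q^{|I|}\sHom(P,\mc O_{\tg})[Y]$.

Consider a cochain of \v Cech degree $p$, of degree $j$ in $\sHom(P,\mc O_{\tg})$, and of degree $l$ in $Y$. Placing it in position $(j+l,p+l)$ gives a double complex, with finitely many positions in each total degree. The first differential is that of $P$, and its cohomology sheaves are $\Lambda^j\mc N$. The second page of the spectral sequence is therefore the hypercohomology of the Koszul complex of $dW_0$ on $\Lambda\mc N$.

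Put $\mf u=(\mf p_{I_0}+\mf p_{I_1})^\perp=\{Y\in\mf n:Y_{i+1,i}=0\text{ for }s_i\in I\}$. There is an exact sequence $0\to\mf u^\perp\to\mc N\to\mf u^*\to0$. On $\mf u^\perp$, the form $dW_0$ gives the regular sequence defining $Y\in\mf u$. After cancelling it, we are left with the Koszul complex
\[
\mathsf{Kos}=\mc O(\mf b\times\mf u)\otimes\Lambda\mf u^*
\]
of the entries of $[X,Y]\in\mf u$. Its exterior generators have bidegree $(0,1)$. The first claim now follows from \eqref{eq-Isik} and Lemma \ref{lem-weights}.

For the second claim, restrict the tower of Lemma \ref{lem-tower} to $Y\in\mf u$. This replaces the middle summand of \eqref{eq-gauge} by a bundle $\mc U$, equal to $\mc V_{k-2}^*$ if $s_{k-1}\in I$ and to $\mc V_{k-1}^*$ otherwise. Let $r$ be its rank. The $k$th stage is then a $\mathbb P^r$-bundle, and the cokernel of \eqref{eq-gauge} has determinant $q^{1-k}t^{-r}\det\mc U$.

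Filter $\Lambda\mf u^*\otimes\Lambda V^*$ by rows. The $k$th row contributes the bundles
\[
\Lambda^j\mc U^*\otimes\mc O(-j-\varepsilon),\qquad0\le j\le r,\quad\varepsilon\in\{0,1\},
\]
where $\varepsilon$ is the degree in $\Lambda V^*$. Only two of them have nonzero direct image. The term $(j,\varepsilon)=(0,0)$ gives $\mc O$. The term $(r,1)$ gives a trivial line bundle in \v Cech degree $r$, of total degree
\[
a\cdot q^{1-k}t^{-r}\cdot(qt)^r=aq^{r+1-k}.
\]
This is $aq^{-1}$ if $s_{k-1}\in I$, and $a$ otherwise. Descending the tower, we obtain $2^n$ copies of $R$, all in position $(0,0)$. So all the spectral sequences degenerate. Multiplying by $q^{|I|}$ gives \eqref{eq-series}.
\end{proof}

\subsection{The comparison theorem}
\begin{prop}\label{prop-embed}
For Bott--Samelson sheaves $\mc B$ and $\mc B'$, the space $\Ext(\mc B,\mc B')$ lies in homological degree zero, and $\varkappa$ maps it isomorphically onto $\Hom(\varkappa\mc B,\varkappa\mc B')$.
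\end{prop}
\begin{proof}
We first show that $\Ext(\one,\mc Z_v)=0$ for $v\ne1$, by induction on $\ell(v)$. Suppose that $v$ is a product of the distinct simple reflections in a set $I$. By \eqref{eq-rank1}, $\mc Z_v$ is the total complex of a cube of injections, with vertices $q^{|I|-|J|}\mc B_J$ for $J\subset I$. By Proposition \ref{prop-distinct}, $\Ext(\one,-)$ takes every vertex to $q^{|I|}R$ in degree zero. The edges stay injective, so they become isomorphisms. The claim follows for such $v$.

These elements include all elements of minimal length in their conjugacy classes. By \cite{GP}, any $v$ can be brought to minimal length by conjugations $v\mapsto svs$ that do not increase the length. If such a conjugation changes $v$ but keeps its length, it rotates a reduced word. It then preserves $\Ext(\one,\mc Z_v)$, by \eqref{eq-BR}. If the length drops, then $v=sv's$ with $v'\ne1$, and
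\[
\Ext(\one,\mc Z_v)\cong\Ext(\one,\mc Z_{v'}*\mc Z_s*\mc Z_s).
\]
By \eqref{eq-rank1}, the last object is built from $\mc Z_{v'}$ and $\mc Z_{v's}$. This completes the induction.

It follows that $\Ext(\one,\mc B)$ is a free $R$-module in degree zero, whose graded rank is the multiplicity of $\mc Z_1$ in $\mc B$. This is the coefficient of $1$, in the standard basis, of $\prod(\tau_s+q)$ in the Hecke algebra with $(\tau_s-1)(\tau_s+q)=0$. By Soergel's formula \cite{So}, it is also the graded rank of $\Hom(R,\varkappa\mc B)$. Self-adjointness of $\mc B_s$ and $B_s$ extends both conclusions to all pairs $\mc B,\mc B'$. Since $\varkappa$ is faithful, the proposition follows.
\end{proof}

Let $\mc S$ be the inverse of $\varkappa$. It is an $R\otimes R$-linear functor from Soergel bimodules to sheaves on $\St$. We abbreviate $\Psi(\mc SB)$ to $\Psi(B)$.

\begin{thm}\label{thm-compare}
For a Soergel bimodule $B$, the module $\Psi(B)$ lies in homological degree zero. There is a natural graded $R$-linear isomorphism $\Psi(B)\cong\HH(B)$, which takes contraction with $X^Nv$ to $d_N$.
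\end{thm}
\begin{proof}
\emph{Step 1: Hilbert series.} Fix $i$ and a homological degree. By Lemma \ref{lem-trace}, the graded dimension of $\mathrm{Tor}_i^S(\Psi(B),\C)$ in that degree defines a trace on the Hecke algebra. A trace is determined by its values on the bimodules $\varkappa\mc B_I$ \cite{GP}. By Proposition \ref{prop-distinct}, $\Psi(B)$ therefore lies in degree zero and is free over $S$. So it is free over $R$. The Hilbert series of $\HH(B)$ is the Jones--Ocneanu trace \cite{Kh}, which also takes the values \eqref{eq-series}. Thus $\Psi(B)$ and $\HH(B)$ have the same Hilbert series.

\emph{Step 2: a common target.} Where $v$ is cyclic for $X$, the bundle $V$ descends to $\mathsf V=S[z]/\prod(z-x_i)$, with $z^N=X^Nv$. Restriction to this open set gives a natural map
\[
\rho:\Psi(B)\to\Hom(R,B)\otimes_S\Lambda\mathsf V^*,
\]
whose target is the hypercohomology of that set in degree zero. If the $x_i$ are distinct, then \eqref{eq-support} forces $Y=0$, and stability means that $v$ is cyclic for $X$. So $\rho$ becomes an isomorphism after inverting the $x_i-x_j$. It is injective by Step 1.

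Let $z^N\in\mathsf V$ act on $\HH(B)$ by $d_N$, for $0\le N<n$. Contracting down to $\HH^0(B)=\Hom(R,B)$ defines a natural map
\[
\rho':\HH(B)\to\Hom(R,B)\otimes_S\Lambda\mathsf V^*.
\]
For $B=R$, it sends $\theta_i$ to the functional $\mathrm{ev}_i:z^N\mapsto x_i^N$. For $B=R\otimes_SR$, it is an isomorphism. Indeed, this bimodule is the complete intersection cut out by the $\sum_i(x_i^{N+1}-x_i'^{N+1})$ with $0\le N<n$, so its Hochschild cohomology is free of rank one over $R\otimes\Lambda(d_0,\dots,d_{n-1})$.

\emph{Step 3: the images agree for $B=R$.} By Step 1, it suffices to show that the image of $\rho$ contains all products of the $\mathrm{ev}_i$. Since $\Psi(R)$ is free, we may check this at a prime $\mf p\subset R$ of height one. Only $\mf p=(x_i-x_j)$ needs an argument.

By the proof of Proposition \ref{prop-distinct}, $\Psi(R)$ is the hypercohomology of $\mathsf{Kos}\otimes\Lambda V^*$ on the tower with $\mf u=\mf n$. This tower has relative dimension $\dim\mf n$ over $R$. Let $\Sigma$ be the zero scheme of $[X,Y]$ over $R_{\mf p}$. Its generic fibre is a point. Its closed fibre parametrizes length two subschemes at a fixed point of the plane, so it is a curve. Hence $\Sigma$ has codimension $\dim\mf n$, and $\mathsf{Kos}$ resolves $\mc O_\Sigma$. Thus $\Psi(R)_{\mf p}=H^0(\Sigma,\Lambda V^*)$.

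On $\Sigma$, the equation $g(X,Y)v=0$ implies $g(X,Y)=0$, and hence $g(x_i,0)=0$. So $g(X,Y)v\mapsto g(x_i,0)$ is a section of $V^*$ extending $\mathrm{ev}_i$, as required.

\emph{Step 4: the general case.} Fix $\mf p$ of height one. The bimodule $R_{\mf p}\otimes_RB$ is a direct sum of localized graph bimodules $R_v$ and of summands of $R_{\mf p}\otimes_SR$ \cite[Section 6]{So}. Decompose an element of $\mathrm{Im}\,\rho$ accordingly. Its components along $R_v$ vanish for $v\ne1$. Its components along copies of $R_{\mf p}$ lie in $(\mathrm{Im}\,\rho')_{\mf p}$, by naturality and Step 3. Its remaining components do so by Step 2.

The module $\HH(B)$ is free over $R$ \cite{Ra}, and $\rho'$ is generically an isomorphism. So $\rho'$ is injective, and its image is the intersection of its localizations at primes of height one. We conclude that $\mathrm{Im}\,\rho\subset\mathrm{Im}\,\rho'$, and Step 1 gives equality. The statement about $d_N$ can be checked generically. There both operators are the contraction $\mathrm{ev}_i\mapsto x_i^N$.
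\end{proof}

\section{Hamiltonians in the matrix model}\label{sec-model}
\subsection{A model for $y$-ified homology}
We return to the braid $\beta$. Put $C=C_0\times\mathrm{Spec}\,\C[y]$ and $U=U_0\times\mathrm{Spec}\,\C[y]$. Write $h_{k-1}(X,X')=\sum_jX^jX'^{\,k-1-j}$. Define a potential $W$, and vector fields $\zeta_k$ that move only $Y$ and $y$, by
\begin{equation}\label{eq-W}
W=\sum_iy_i(x_i-x'_\bi)-\tr Y(X-X'),\qquad\zeta_k(y_i)=h_{k-1}(x_i,x'_\bi),\qquad\zeta_k(Y)=h_{k-1}(X,X').
\end{equation}
A telescoping sum gives
\begin{equation}\label{eq-zetaW}
\zeta_k(W)=\Bigl(\sum_ix_i^k-\tr X^k\Bigr)-\Bigl(\sum_ix_i'^k-\tr X'^k\Bigr),
\end{equation}
which vanishes on $C$.

Fix an integer $m\ge2$. Let $\mc A_w=\mc O_{\tg\times\tg}[\eta,\xi_1,\dots,\xi_n,u_1,\dots,u_m]$, with
\[
d\eta=X-X',\qquad d\xi_i=x_i-x'_\bi,\qquad du_k=\sum_ih_{k-1}(x_i,x'_\bi)\xi_i-\tr\bigl(h_{k-1}(X,X')\eta\bigr).
\]
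A dg $\mc A_w$-module $\mc F$ gives a factorization $\mc F[Y,y]$ of $W$, with
\[
\bd=d+\sum_iy_i\xi_i-\tr(Y\eta).
\]
The operators $\nabla_k=\zeta_k+u_k$, for $k\le m$, commute with $\bd$.

By \eqref{eq-GHM}, the complex $\mc ST_\beta$ is an $\mc A_w$-module with $\eta=0$. Resolve it by $P_\beta$, using Lemma \ref{lem-resolve}. In the same way, resolve $\one$ by an $\mc A_1$-module $P_0$, and denote its operators by $\xi_i^0$ and $u_k^0$. Following the coproduct of \cite{GHM}, we make $K\otimes_RP_0$ an $\mc A_w$-module by
\[
\xi_i=e_i+\xi^0_\bi,\qquad u_k=u_k^K+u_k^0+\sum_ih_{k-2}(x_i,x_\bi,x'_\bi)\,e_i\,\xi^0_\bi.
\]
The required formula for $du_k$ follows from $h_{k-1}(z_1,z_3)-h_{k-1}(z_2,z_3)=(z_1-z_2)h_{k-2}(z_1,z_2,z_3)$. We apply Section \ref{sec-poly} to
\[
M_1=(K\otimes_RP_0)[Y,y],\qquad M_2=P_\beta[Y,y].
\]

We will use the graded Nakayama lemma in the following form. A complex of free $\C[y]$-modules is acyclic if it is acyclic modulo $y$ and its cohomology is bounded below.

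\begin{prop}\label{prop-rigid}
The natural maps $R[y]\to\bH_G(C,\sEnd M_i)$ are surjective for $i=1,2$.
\end{prop}
\begin{proof}
The complexes $\check C_G(C,\sEnd M_i)$ are bounded below for covers pulled back from $\tg\times\tg$. By \eqref{eq-Isik} and Proposition \ref{prop-embed}, the complex for $M_2$ computes, modulo $y$, the endomorphisms of $T_\beta$ up to homotopy. These form the ring $R$, because $T_\beta$ is invertible. Hence $\bH_G(C,\sEnd M_2)=R[y]$.

In the same way, $\End_R(K)[y]\to\check C_G(C,\sEnd M_1)$ is a quasi-isomorphism. Now $K[y]$ is the Koszul factorization of the quadratic form $\sum_jz_j(x_j-x_{\bar\jmath})$. Its endomorphism cohomology is the quotient of $R[y]$ by the $z_j$ and the $x_j-x_{\bar\jmath}$.
\end{proof}

\begin{prop}\label{prop-model}
There is a graded $R[y]$-linear isomorphism
\[
\bH_G\bigl(U,\sHom(M_1,M_2)\otimes\Lambda V^*\bigr)\cong\HY(L).
\]
It takes $\nabla_k$ to $F_k$, and contraction with $X^Nv$ to $d_N$.
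\end{prop}
\begin{proof}
The cohomology sheaves of $\sHom(M_1,M_2)$ are supported over the diagonal of $\tg\times\tg$, on the locus where $Y\in\mf b$ has diagonal $y$. By Lemma \ref{lem-tower}, the left side is finitely generated over $R[y]$. In particular it is bounded below.

Replace $M_2$ by $\mc ST_\beta[Y,y]$, which is compatible with all the operators. Put $\widetilde\Psi(B)=\check C_G(U_0,\sHom(P_0[Y],\mc SB[Y])\otimes\Lambda V^*)$. This complex is functorial in $B$, and we call its homological degree the inner degree. The left side is computed by
\[
\mathsf C=\Hom_R(K,\widetilde\Psi(T_\beta))[y].
\]
The differential of $\mathsf C$ is the sum of the inner differential, the differential of Lemma \ref{lem-closure}, and terms containing $\xi^0$. The operator $\nabla_k$ is the operator $[F_k,-]$ of that lemma, plus terms containing $\xi^0$, $u^0$ or $\dif/\dif Y$. All the extra terms lower the inner degree.

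Let $\mathsf C'\subset\mathsf C$ be obtained by replacing $\widetilde\Psi$ with its canonical truncation $\tau_{\le0}\widetilde\Psi$. It is a subcomplex, stable under $\nabla_k$ and under contraction with $X^Nv$. Projection to inner cohomology in degree zero kills the extra terms. So we have chain maps
\[
\mathsf C\longleftarrow\mathsf C'\longrightarrow\Hom_R(K,\HH(T_\beta))[y]
\]
which intertwine the operators. Both are quasi-isomorphisms modulo $y$, by Theorem \ref{thm-compare}. The first is a quasi-isomorphism because $\mathsf C/\mathsf C'$ is bounded below. Hence the cohomology of $\mathsf C'$ is bounded below, and the second is a quasi-isomorphism too. Now apply Lemma \ref{lem-closure}.
\end{proof}

\subsection{The class of a Hamiltonian}
Put $Q=\g\times\C^n$, and map $\tg$ to $Q$ by $(X,x)$. Consider
\[
C_{00}=Q\times Q\times Q,\qquad C_{10}=\tg\times Q\times Q,\qquad C_{01}=Q\times\tg\times Q,\qquad C_{11}=\tg\times\tg\times Q=C,
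\]
where the last factor has coordinates $(Y,y)$. Formulas \eqref{eq-W} and \eqref{eq-zetaW} make sense on all four spaces.

On $C_{ij}$, take the vector fields along the last factor and along the factors $\tg$. Let $\mc P_{ij}$ be their exterior algebra, with $d\zeta=\zeta(W)$. Thus $\mc P_{11}=\mc P$. Using covers pulled back from the flag varieties, we obtain a commutative square of complexes
\begin{equation}\label{eq-square}
\begin{array}{ccc}
\check C_G(\mc P_{00})&\longrightarrow&\check C_G(\mc P_{01})\\
\downarrow&&\downarrow\\
\check C_G(\mc P_{10})&\longrightarrow&\check C_G(\mc P).
\end{array}
\end{equation}

\begin{lem}\label{lem-square}
\begin{enumerate}
\item[(i)] The Lie derivatives $L_{\zeta_k}$ act on the square \eqref{eq-square} by chain maps.
\item[(ii)] The cohomology of $\mc P_{00}$ is the ring of polynomials in $(X,x,Y,y)$. On it, $L_{\zeta_k}$ is the derivation $Y\mapsto kX^{k-1}$, $y_i\mapsto kx_i^{k-1}$.
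\item[(iii)] The spaces $\bH_G(\mc P_{10})$ and $\bH_G(\mc P_{01})$ both equal $R[y]$, and so are even. The maps to them from $\bH_G(\mc P_{00})$ are given by $X=\mathrm{diag}(x)$, $Y=\mathrm{diag}(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
The field $\zeta_k$ points along the last factor, so $L_{\zeta_k}$ preserves each $\mc P_{ij}$ and commutes with the pullbacks. Each term of \eqref{eq-zetaW} vanishes when the corresponding factor is $\tg$. Hence the vector fields in $\mc P_{ij}$ kill $\zeta_k(W)$, and $L_{\zeta_k}$ commutes with $d$. This proves (i).

Part (ii) holds because $\mc P_{00}$ is the Koszul complex of the regular sequence formed by the entries of $X-X'$ and the $x_i-x'_\bi$.

For (iii), write $C_{10}=G\times_{\mathsf B}(\mf b\times Q\times Q)$. The fields along the last factor and along $\mf b$ give a regular sequence of linear forms. These identify the second factor with the first, and impose that $Y\in\mf b$ has diagonal $y$. What remains is $\mc O(\mf b\times\mf b)\otimes\Lambda(\g/\mf b)$. Since $\g/\mf b\cong\mf n^*$, Lemma \ref{lem-weights} gives $R[y]$. The case of $\mc P_{01}$ is the same, after a simultaneous permutation of the diagonal entries.
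\end{proof}

For a noncommutative polynomial $f\in\C\langle x,y\rangle$, define an invariant function on $C_{00}$ by
\[
H_f=\sum_if(x_i,y_i)-\tr f(X,Y).
\]
By Lemma \ref{lem-square}(iii), there are odd cochains $\alpha\in\check C_G(\mc P_{10})$ and $\alpha'\in\check C_G(\mc P_{01})$ whose differentials both equal $H_f$.

\begin{defn}
The \emph{Hamiltonian class} of $f$ is $\Phi_f=[\alpha'-\alpha]\in\bH_G(C,\mc P)$.
\end{defn}

By the evenness in Lemma \ref{lem-square}(iii), $\Phi_f$ does not depend on $\alpha$ and $\alpha'$. It is also unchanged if $H_f$ is replaced by a cohomologous cocycle of $\check C_G(\mc P_{00})$, since this adds the same cochain to $\alpha$ and $\alpha'$.

\begin{thm}\label{thm-classes}
The class $\Phi_f$ depends only on the image of $f$ in $\C[x,y]$. Moreover $\Phi_1=0$,
\[
\Phi_{x^k}=[\zeta_k],\qquad L_{\zeta_k}\Phi_f=\Phi_{\{x^k,f\}}.
\]
\end{thm}
\begin{proof}
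Put $\mu=[X,Y]$ and $\mu'=[X',Y]$. Suppose that $f$ lies in the commutator ideal. By cyclicity of the trace, $H_f=\tr(\mu\,g(X,Y))$ for some $g\in\C\langle x,y\rangle$. Modulo the commutator ideal, $g$ is a linear combination of powers $\ell^r$ of nonzero linear forms. We have $\tr(\mu\ell^r)=0$, because $\mu=[\ell,\ell']$ for another linear form $\ell'$. Hence $H_f$ is a linear combination of functions $\tr(\mu A\mu A')$, where $A$ and $A'$ are words in $X$ and $Y$. In $\mc P_{00}$, such a function is cohomologous to $\tr(\mu A\mu'A')$.

An element $u\in\g$, acting on the first factor $\tg$ alone, sends $W$ to $-\tr(u\mu)$. So there is an equivariant matrix $\Theta$ of vector fields along the first factor with $d\Theta=\mu$. Likewise there is a matrix $\Theta'$ along the second factor with $d\Theta'=\mu'$. We may therefore take
\[
\alpha=\tr(\Theta A\mu'A'),\qquad\alpha'=\tr(\mu A\Theta'A').
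\]
Then $\alpha'-\alpha=d\tr(\Theta A\Theta'A')$ on $C$. Thus $\Phi_f=0$, which proves the first claim.

We have $H_1=0$. For $f=x^k$, the function $H_f$ vanishes on $C_{10}$, and equals $\zeta_k(W)$ on $C_{01}$ by \eqref{eq-zetaW}. So we may take $\alpha=0$ and $\alpha'=\zeta_k$.

Finally, let $f'$ be the image of $f$ under the derivation $x\mapsto0$, $y\mapsto kx^{k-1}$. It is a lift of $\{x^k,f\}$. By Lemma \ref{lem-square}(ii), $L_{\zeta_k}H_f$ is cohomologous to $H_{f'}$. By Lemma \ref{lem-square}(i), it has the primitives $L_{\zeta_k}\alpha$ and $L_{\zeta_k}\alpha'$. This gives the last formula.
\end{proof}

\begin{example}\label{ex-QS}
The derivation $\dif x_i=x_i^2$ of \cite{QS} extends to a vector field on $C$ which fixes the flags and preserves $W$:
\[
\dif X=X^2,\qquad\dif X'=X'^2,\qquad\dif Y=-YX-X'Y,\qquad\dif y_i=-(x_i+x'_\bi)y_i.
\]
Its component along the first factor is a primitive $\alpha$ of $H_{x^2y}$, and we may take $\alpha'=\alpha-\dif$. Hence $\Phi_{x^2y}=-[\dif]$.
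\end{example}

\section{The action on link homology}\label{sec-main}
\subsection{Operators up to twists}
We regard $R_L$ as a space of multiplication operators on $\HY(L)$.

\begin{prop}\label{prop-twists}
Fix $m\ge2$. There are linear maps $f\mapsto\overline D_f\in\End\HY(L)/R_L$ and $g\mapsto\iota_g\in\End\HY(L)$ with the following properties for $k\le m$.
\begin{enumerate}
\item[(i)] The degree of $\overline D_{x^iy^j}$ is $q^{i-1}t^{j-1}$. We have $\overline D_1=0$, $\overline D_{x^k}=F_k$ and $[F_k,\overline D_f]=\overline D_{\{x^k,f\}}$.
\item[(ii)] The degree of $\iota_{x^iy^j}$ is $q^it^ja^{-1}$. The $\iota_g$ anticommute, $\iota_{x^N}=d_N$, and $[F_k,\iota_g]=\iota_{\{x^k,g\}}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the model of Proposition \ref{prop-model}. By Proposition \ref{prop-rigid}, the hypothesis of Proposition \ref{prop-lift} holds, and the ambiguity there is multiplication by $R_L$. Put $\overline D_f=\mathsf D(\Phi_f)$. Part (i) follows from Theorem \ref{thm-classes}.

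For $g\in\C\langle x,y\rangle$, let $\iota_g$ be contraction with $g(X,Y)v$. These operators anticommute. By Lemma \ref{lem-jacobian}, the entries of $[X,Y]$ and of $X-X'$ act by zero on hypercohomology. So $\iota_g$ depends only on the image of $g$ in $\C[x,y]$. The operator $[\nabla_k,\iota_g]$ is contraction with $\zeta_k(g(X,Y))v$. Modulo those entries, this vector equals $\{x^k,g\}(X,Y)v$.
\end{proof}

\subsection{Proof of the main theorem}
Let $\C[x,y]_k$ denote the forms of degree $k$. Identify $\mf{sl}_2$ with $\C[x,y]_2$, so that $x^2/2$ is the raising operator and $-xy$ is the weight operator. Then $\C[x,y]_k$ is irreducible, with highest weight vector $x^k$.

The action in Theorem \ref{thm-GHM}(ii) preserves the total degree $\deg_q+\deg_t$, and $\HY(L)$ is finite dimensional in each total degree. The operators of a given total degree therefore form a product of finite-dimensional $\mf{sl}_2$-modules. We use three elementary facts about a submodule $\mathbf E$ of such a product.
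\begin{enumerate}
\item[(a)] A vector of weight $k$ in $\mathbf E$ killed by the raising operator is the image of $x^k$ under a unique equivariant map $\C[x,y]_k\to\mathbf E$.
\item[(b)] A weight-preserving map from a finite-dimensional module to $\mathbf E$ is equivariant if it commutes with the raising operator.
\item[(c)] An equivariant map $\C[x,y]_k\otimes E\to\mathbf E$ that vanishes on $x^k\otimes E$ is zero.
\end{enumerate}
By (b), the inclusion of $R_L$ in the operators is equivariant. In each total degree its image is finite dimensional, and hence is a direct summand. So the three facts also apply to operators modulo $R_L$.

\begin{defn}\label{def-D}
For $k\ge1$, let $f\mapsto D_f$ be the $\mf{sl}_2$-equivariant map on $\C[x,y]_k$ with $D_{x^k}=F_k$. Put $D_1=0$.
\end{defn}

This map exists by (a), since $[F_2,F_k]=0$. On quadratic forms it is the given action of $\mf{sl}_2$. It is determined by the gradings and the $F_k$, so it is a link invariant by Theorem \ref{thm-GHM}(i). By (b), the map $g\mapsto\iota_g$ is equivariant too, so it does not depend on $m$. Equivariance gives the statement about mirrors in the introduction.

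\begin{thm}\label{thm-main}
For all $f,g\in\C[x,y]$,
\[
[D_f,D_g]=D_{\{f,g\}},\qquad[D_f,\iota_g]=\iota_{\{f,g\}},\qquad[D_f,g(x_c,y_c)]=\{f,g\}(x_c,y_c).
\]
\end{thm}
\begin{proof}
Choose $m$ larger than $\deg f+\deg g$ and at least $2$. The last two identities hold for $f=x^k$, by Proposition \ref{prop-twists}(ii) and Theorem \ref{thm-GHM}(i). They hold for all $f$ by (c).

By Proposition \ref{prop-twists}(i) and (b), the map $\overline D$ is equivariant. It agrees with $D$ on $x^k$ for $k\le m$, so $D\equiv\overline D$ modulo $R_L$ in degrees at most $m$. Consider the equivariant map
\[
\Omega(f,g)=[D_f,D_g]-D_{\{f,g\}}.
\]
Since $[F_k,R_L]\subset R_L$, Proposition \ref{prop-twists}(i) gives $\Omega(x^k,g)\in R_L$. By (c), $\Omega(f,g)$ is multiplication by some $p\in R_L$ for any $f$ and $g$. It remains to show that $p=0$.

Let $r>0$ be the rank of $\HY(L)$ over $R_L$. The double dual of $\Lambda^r\HY(L)$ is a graded reflexive module of rank one. It is therefore free on a homogeneous generator $\varpi$. An operator on $\HY(L)$ that satisfies the Leibniz rule for a derivation of $R_L$ induces an operator on $R_L\varpi$, and this assignment preserves brackets. By the third identity, it applies to every $D_f$.

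The operator $F_k$ lowers the $t$-degree, and $D_{y^2}$ lowers the $q$-degree. So both kill $\varpi$. By Definition \ref{def-D}, every $D_f$ is a linear combination of iterated brackets of these operators. Hence $\Omega(f,g)$ kills $\varpi$. But multiplication by $p$ induces multiplication by $rp$ on $R_L\varpi$. Therefore $p=0$.
\end{proof}

\begin{cor}\label{cor-knots}
For a knot $L$, the operators $D_f$ with $f\in\mc H_2^{\ge2}$ and all the $\iota_g$ act on $\rHHH(L)$, with the same relations. In particular, the differentials $d_N$, $N\ge1$, and their mirrors pairwise anticommute.
\end{cor}
\begin{proof}
In the decomposition of Theorem \ref{thm-GHM}(iii), the operator $\iota_1=\sum\dif/\dif\theta_i$ is $\dif/\dif\theta$. Thus $\rHHH(L)=\ker\iota_1/(x,y)\ker\iota_1$. All the $D_f$ and $\iota_g$ preserve $\ker\iota_1$. The $\iota_g$ are $\C[x,y]$-linear, and $\{f,-\}$ preserves the ideal $(x,y)$ when $f\in\mc H_2^{\ge2}$.
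\end{proof}

This completes the proof of the theorem stated in the introduction.

\section{Examples}\label{sec-ex}
\subsection{Unlinks}
For the identity braid, $\HY=R[y]\otimes\Lambda(\theta)$ and $F_k=\sum kx_i^{k-1}\dif/\dif y_i$. Equivariance gives
\begin{equation}\label{eq-unlink}
D_f=\sum_i\Bigl(f_x(x_i,y_i)\frac{\dif}{\dif y_i}-f_y(x_i,y_i)\frac{\dif}{\dif x_i}\Bigr),\qquad\iota_g=\sum_ig(x_i,y_i)\frac{\dif}{\dif\theta_i}.
\end{equation}
On $R$, the operator $-D_{x^2y}$ is the derivation of \cite{QS}, as in Example \ref{ex-QS}. The two differ in positive Hochschild degree: our $\theta_i$ are invariant, while the odd generators of \cite{QS} carry a linear twist.

\subsection{Two-strand torus links}
Let $r\ge1$. The link splitting map embeds $\HY(T(2,2r))$ in the homology of the two-component unlink. In Hochschild degree zero, its image is the ideal $(x_1-x_2,y_1-y_2)^r$ \cite{GH}. This map commutes with the $F_k$ and the $d_N$. So the action is the restriction of \eqref{eq-unlink}.

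The reduced homology of $T(2,2r+1)$ occupies two Hochschild degrees. Up to shifts, they are $\C[x,y]_r$ and $\C[x,y]_{r-1}$. Each has a single total degree, so forms of degree at least three act by zero. Since $d_1\ne0$, the operators $\iota_x$ and $\iota_y$ are the multiplication maps $\C[x,y]_{r-1}\to\C[x,y]_r$, up to a common nonzero scalar. Higher Hamiltonians do act nontrivially on other knots: on $\rHHH(T(n,n+1))$, the operator $D_{x^k}$ is nonzero for $2\le k\le n$ \cite{GM}.

\begin{thebibliography}{HMMS}
\bibitem[BFK]{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).
\bibitem[BGHW]{BGHW} W.~Ballinger, E.~Gorsky, M.~Hogancamp, J.~Wang, \emph{Stable deformed $\mf{gl}_N$ homology of torus knots}, arXiv:2507.00175.
\bibitem[Be]{Be} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).
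\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[CG]{CG} A.~Chandler, E.~Gorsky, \emph{Structures in HOMFLY-PT homology}, Exp. Math. 33 (2024).
\bibitem[Do]{Do} C.~Dodd, \emph{Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras}, arXiv:1108.4028.
\bibitem[DGR]{DGR} N.~Dunfield, S.~Gukov, J.~Rasmussen, \emph{The superpolynomial for knot homologies}, Exp. Math. 15 (2006).
\bibitem[EP]{EP} A.~Efimov, L.~Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory 9 (2015).
\bibitem[GP]{GP} M.~Geck, G.~Pfeiffer, \emph{On the irreducible characters of Hecke algebras}, Adv. Math. 102 (1993).
\bibitem[GH]{GH} E.~Gorsky, M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).
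\bibitem[GHM]{GHM} E.~Gorsky, M.~Hogancamp, A.~Mellit, \emph{Tautological classes and symmetry in Khovanov--Rozansky homology}, arXiv:2103.01212.
\bibitem[GM]{GM} E.~Gorsky, A.~Mellit, \emph{Tautological classes for $(n,n+1)$ torus knots}, arXiv:2601.16877.
\bibitem[GNR]{GNR} E.~Gorsky, A.~Negu\c t, J.~Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology}, Adv. Math. 378 (2021).
\bibitem[HMMS]{HMMS} T.~Hausel, A.~Mellit, A.~Minets, O.~Schiffmann, \emph{$P=W$ via $\mc H_2$}, arXiv:2209.05429.
\bibitem[Hi]{Hi} Y.~Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models}, Compos. Math. 153 (2017).
\bibitem[Is]{Is} M.~U.~Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).
\bibitem[KRS]{KRS} A.~Kapustin, L.~Rozansky, N.~Saulina, \emph{Three-dimensional topological field theory and symplectic algebraic geometry I}, Nuclear Phys. B 816 (2009).
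\bibitem[Kh]{Kh} M.~Khovanov, \emph{Triply-graded link homology and Hochschild homology of Soergel bimodules}, Internat. J. Math. 18 (2007).
\bibitem[KR08]{KR} M.~Khovanov, L.~Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. 12 (2008).
\bibitem[KR16]{KRWitt} M.~Khovanov, L.~Rozansky, \emph{Positive half of the Witt algebra acts on triply graded link homology}, Quantum Topol. 7 (2016).
\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.
\bibitem[OR18]{OR1} A.~Oblomkov, L.~Rozansky, \emph{Knot homology and sheaves on the Hilbert scheme of points on the plane}, Selecta Math. 24 (2018).
\bibitem[OR20]{OR2} A.~Oblomkov, L.~Rozansky, \emph{Soergel bimodules and matrix factorizations}, arXiv:2010.14546.
\bibitem[QS]{QS} Y.~Qi, J.~Sussan, \emph{On some $p$-differential graded link homologies}, Forum Math. Pi 10 (2022).
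\bibitem[Qu]{Qu} D.~Quillen, \emph{Superconnections and the Chern character}, Topology 24 (1985).
\bibitem[Ra]{Ra} J.~Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19 (2015).
\bibitem[So]{So} W.~Soergel, \emph{Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu 6 (2007).
\end{thebibliography}
\end{document}
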